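\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lm}[prop]{Lemma}
\newtheorem{conj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rmk}{Remark}

\newcommand{\bbz}{\mathbb Z}
\newcommand{\bbr}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\B}{\mathcal B}
\newcommand{\ep}{\epsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\al}{\alpha}
\newcommand{\om}{\omega}
\newcommand{\wh}{\widehat}

\begin{document}

\title[A resonant polynomial progression]{An ergodic theorem for the resonant progression $x,\,x+n,\,x+2n,\,x+n^2$ and a related recurrence theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that in every measure-preserving system the averages of $f_1(T^nx)f_2(T^{2n}x)f_3(T^{n^2}x)$ converge for almost every $x$, once a set of lengths of logarithmic density zero is removed. The removed set obeys a universal bound, and the logarithmic averages converge almost everywhere. This pattern has a quadratic modulation symmetry, so it admits no Sobolev improving estimate. The main tools are an $\ell^2$ inverse theorem which replaces that estimate, and a stopping time argument for clusters of quadratic phases.
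\end{abstract}
\maketitle

\section{Introduction}

Furstenberg \cite{Fu} proved Szemer\'edi's theorem by studying multiple ergodic averages, and Bergelson and Leibman \cite{BL1} extended the theorem to polynomial patterns. The corresponding averages converge in norm \cite{HK,Lei,W}. Their pointwise behavior is the subject of the following conjecture.

\begin{conj}[\cite{BL2}]\label{conj}
Polynomial multiple ergodic averages of bounded functions, for transformations generating a nilpotent group, converge almost everywhere.
\end{conj}

For one transformation, Bourgain proved this for one polynomial iterate \cite{B1} and for two linear iterates \cite{B2}. Krause, Mirek and Tao \cite{KMT} treated the pair $n,P(n)$. Kosz, Mirek, Peluse, Wan and Wright \cite{KMPWW} treated any number of polynomials of distinct degrees. Song \cite{Song} settled the nilpotent case for one function. The preprint \cite{OA} and its companions cover three linear iterates in all systems, and any number of them in mixing systems. For flows we refer to \cite{CDKR} and to the work of He and Zhu \cite{HZ}, which is the starting point of this note.

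The multilinear results in this list that involve a nonlinear iterate all rest on a smoothing inequality: the average is small unless a function has spectrum near the origin or, in discrete time, near rationals of small denominator. It is natural to ask what happens when smoothing fails. The basic example is
$$
A_N(f_1,f_2,f_3)(x)=\frac1N\sum_{n=1}^Nf_1(T^nx)f_2(T^{2n}x)f_3(T^{n^2}x).
$$
Indeed, every polynomial $\phi(y)=\theta y^2+\xi y$ satisfies
\begin{equation}\label{res}
\phi(x+n)-\tfrac12\phi(x+2n)+\theta(x+n^2)=\tfrac12\phi(x)+\theta x .
\end{equation}
Thus every frequency $\theta$ of $f_3$ can resonate with quadratic phases in $f_1$ and $f_2$. For the same reason $n,2n,n^2$ is an exceptional case in Frantzikinakis' description \cite{Fr} of the characteristic factors for three polynomials. When $f_3$ is an eigenfunction, almost everywhere convergence follows from \cite{AM}. We know of no earlier pointwise result for general systems and general $f_3$. Our main result is the following.

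\begin{thm}\label{t1}
There is an absolute constant $c>0$ with the following property. Let $T$ be an invertible measure-preserving transformation of a probability space $(X,\mu)$, let $f_1,f_2,f_3\in L^\infty(X)$, and let $A$ be the $L^2$ limit of $A_N=A_N(f_1,f_2,f_3)$. Then for almost every $x$, every $\ep>0$ and all $L\ge3$,
\begin{equation}\label{thin}
\sum_{\substack{N\le L\\ |A_N(x)-A(x)|>\ep}}\frac1N\ \lesssim_{x,\ep}\ (\log L)\exp\big(-(\log\log L)^c\big).
\end{equation}
In particular, for almost every $x$ we have $A_N(x)\to A(x)$ along a set of logarithmic density one, and
\begin{equation}\label{log}
\lim_{L\to\infty}\frac1{\log L}\sum_{n=1}^L\frac{f_1(T^nx)f_2(T^{2n}x)f_3(T^{n^2}x)}n=A(x).
\end{equation}
\end{thm}

\begin{rmk}
No mixing or spectral hypothesis is made. The theorem does fall short of Conjecture~\ref{conj} for this pattern, which asserts that the sum in \eqref{thin} has a bounded number of terms. Remark~\ref{last} explains where the exceptional lengths come from.
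\end{rmk}

As a consequence we obtain a pointwise form of the polynomial Szemer\'edi theorem for this pattern.

\begin{thm}\label{t2}
Let $E\subset X$ be measurable. For almost every $x\in E$, the set $\{n\ge1: T^nx,\,T^{2n}x,\,T^{n^2}x\in E\}$ has a logarithmic density, and this density is positive.
\end{thm}

Both theorems follow from estimates on $\bbz$, where $Tx=x+1$. The first estimate is our substitute for smoothing. It is important that $f_3$ is measured in $\ell^2$. By \eqref{res}, the supremum in it cannot be restricted to major arcs.

\begin{thm}\label{t3}
There is $C>0$ such that the following holds with $\B(\de)=\exp(\log^C(2/\de))$. Let $0<\de\le\frac12$ and $N\ge\B(\de)$, let $J$ be an interval of length $N^2$, let $|f_1|,|f_2|\le1$, and let $f_3$ be finitely supported. Then
$$
\E_{x\in J}|A_N(f_1,f_2,f_3)(x)|\le\de N^{-1}\|f_3\|_{\ell^2}+\B(\de)N^{-2}\|\wh{f_3}\|_\infty .
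$$
\end{thm}

Let $\nu_k$ be the probability measure on the integers of $[2^{2^k},2^{2^{k+1}})$ with weights proportional to $1/N$. The second estimate is the main technical result of this note.

\begin{thm}\label{t4}
There is an absolute $c>0$ such that for every $\ep>0$ there are $M$ and $k_0$ with the following property. Let $k_1\ge k_0$, let $S=2^{k_1+2}$, and let $|f_1|,|f_2|,|f_3|\le1$ on $\bbz$. For all but a proportion $\ep$ of the points $x\in[0,4^S)$, there is a sequence $\Phi(N)$ which changes value at most $M$ times and satisfies
\begin{equation}\label{fin}
\nu_k\{N:|A_N(x)-\Phi(N)|>\ep\}\le2^{-k^c},\qquad k_0\le k\le k_1 .
\end{equation}
\end{thm}

As in \cite{CDR,HZ}, we split each function into a uniform part and a structured part. In those papers the structured part is small by a sublevel set estimate. Here it is the main term, and we must control its dependence on the scale. We show that, up to an error of energy $\eta$, it changes about $\eta^{-1}$ times. Such an error affects the average only on a proportion $\eta^{5/4}$ of each interval. The gap between these two exponents gives Theorem~\ref{t4}.

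Several ideas are borrowed. The use of a factorial modulus at large scales goes back to \cite{B1}, and the selection of trees to \cite{LT}. Improving estimates obtained one prime at a time come from \cite{KMT}. Theorem~\ref{t3} uses dual functions as in \cite{PP}, and lowers the step of a nilsequence by Leng's method \cite{Len,Len2}.

Section~\ref{s2} derives Theorems~\ref{t1} and~\ref{t2} from Theorem~\ref{t4}. Section~\ref{s3} reduces Theorem~\ref{t4} to two propositions. The first is proved in Section~\ref{s4}, together with Theorem~\ref{t3}, and the second in Section~\ref{s5}.

\medskip
\noindent{\bf Notations.} Intervals are intervals of integers, and $[N]=\{1,\dots,N\}$. We write $e(t)=e^{2\pi it}$, $e_\theta(y)=e(\theta y)$ and $\wh f(\theta)=\sum_yf(y)e(-\theta y)$. The distance from $t\in\bbr$ to $\bbz$ is $\|t\|$. Averages are denoted by $\E$, and we put $\langle f,g\rangle_I=\E_If\bar g$ and $\|f\|_I^2=\langle f,f\rangle_I$. On a finite group, norms and Fourier coefficients are defined by averages. The notation $a\lesssim b$ means $a\le Cb$, where $C$ is absolute unless subscripts indicate otherwise.

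\section{Proof of the applications}\label{s2}

\subsection{An ergodic theorem}

\begin{proof}[Proof of Theorem~\ref{t1}]
We may assume $|f_i|\le1$. Fix $\ep>0$. After replacing $\ep$ by $2\ep$ in \eqref{fin}, we may require $\Phi$ to take values in a fixed finite $\ep$-net of the unit disc. Let $X_{k_1}$ be the set of $x\in X$ for which such a sequence $\Phi$ exists. It is measurable and decreases with $k_1$. Apply Theorem~\ref{t4} to the functions $y\mapsto f_i(T^yx)$ and integrate in $x$. This gives $\mu(X_{k_1})\ge1-\ep$.

If $x\in\bigcap X_{k_1}$, a diagonal argument produces one sequence $\Phi$ with at most $M$ changes which works for all $k\ge k_0$. It is eventually equal to a constant $a_\ep(x)$. Take $\ep=2^{-m}$. By the Borel--Cantelli lemma, for almost every $x$ these constants exist for all large $m$. They satisfy $|a_\ep-a_{\ep'}|\le2\ep+2\ep'$, so they have a limit $a(x)$. For every $\ep>0$ we then have
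$$
\nu_k\{N:|A_N(x)-a(x)|>\ep\}\le2^{-k^c}\quad\text{for all large }k.
$$
The support of $\nu_k$ has harmonic sum $O(2^k)$. Summing in $k$ gives \eqref{thin} with $a$ in place of $A$ and $c/2$ in place of $c$. Hence the logarithmic means of $A_N(x)$ tend to $a(x)$, and bounded convergence shows that $a=A$ almost everywhere. Partial summation gives \eqref{log}.
\end{proof}

\subsection{A recurrence theorem}

\begin{proof}[Proof of Theorem~\ref{t2}]
Take $f_i=1_E$. By \eqref{log}, the density exists and equals $A(x)$. Put $E'=E\cap\{A=0\}$. Then
$$
\int_{E'}A_N(1_{E'},1_{E'},1_{E'})\,d\mu\le\int_{E'}A_N(1_E,1_E,1_E)\,d\mu\longrightarrow0 .
$$
The polynomial recurrence theorem \cite{BL1} forces $\mu(E')=0$.
\end{proof}

\section{Main reductions}\label{s3}

Fix $S$ and $f_1,f_2,f_3$ as in Theorem~\ref{t4}. Let $\PP$ be the uniform measure on $I^*=[0,4^S)$. For $0\le s\le S$, let $I_s(x)$ and $J_s(x)$ be the dyadic intervals of lengths $2^s$ and $4^s$ containing $x$. We call them the \emph{short} and the \emph{long} interval of scale $s$. For a short interval $I$, we write $J(I)$ for the long interval of the same scale containing it.

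To each large integer $j$, called a \emph{level}, we attach the parameters
\begin{gather*}
\eta=2^{-j},\qquad \tau=\exp(-j^{C_0}),\qquad \sigma=\tau^{20},\qquad K=\tau^{-60},\\
\ell=\lceil\log_2K\rceil,\qquad D=\lceil K^{C_1}\rceil,\qquad Q=D!\,.
\end{gather*}
Here $C_0$ is chosen so that $\tau\B(\eta^5)\le\eta^7$ for the functions $\B$ of Theorem~\ref{t3} and Lemma~\ref{cyc}, and $C_1$ is a large absolute constant. We display the index $j$ only when several levels occur.

\subsection{The decomposition}

Suppose we are given an interval $I$, a function $F$ with $|F|\le1$, a number $\kappa\in(0,1)$, and a finite list of unimodular functions $\chi$, called \emph{atoms}. For a formal sum $v=\sum c_\chi\chi$ put
$$
[v]_I^2=\|v\|_I^2+\kappa^2\sum|c_\chi|^2,\qquad \mathcal L_I(v)=2\operatorname{Re}\langle F,v\rangle_I-[v]_I^2 .
$$
The maximizer $u$ of $\mathcal L_I$ is called the \emph{$\kappa$-fit} of $F$. It satisfies
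\begin{equation}\label{fit}
\mathcal L_I(v)=[u]_I^2-[u-v]_I^2,\qquad [u]_I\le1,\qquad\|F-u\|_I\le1 .
\end{equation}
For a listed atom we have $|\langle F-u,\chi\rangle_I|=\kappa^2|c_\chi|\le\kappa$. If $|\langle F-u,\chi\rangle_I|>\kappa$ for some other atom, then adding it to the list increases $[u]_I^2$ by at least $\kappa^2/2$.

We construct lists from the top scale downwards. On a long interval $J$, start with the union of the list of its parent and its own list at the previous level, whenever these exist. Let $u_{3,J}$ be the $\tau$-fit of $f_3$ by the listed atoms $e_\theta$, $\theta\in[0,1)$. Add frequencies one at a time until
\begin{equation}\label{flat3}
|\langle f_3-u_{3,J},e_\theta\rangle_J|\le\tau\quad\text{for all }\theta .
\end{equation}
Call the resulting list $\Theta_J$.

On a short interval $I$ we list polynomials $\phi(y)=\theta y^2+\xi y$ with $\theta\in\Theta_{J(I)}$ and $\xi\in[0,2)$, starting with the list of the parent. Let $u_{1,I}$ and $u_{2,I}$ be the $\sigma$-fits of $f_1$ by the atoms $e(\phi)$ and of $f_2$ by the atoms $e(-\phi/2)$. Add polynomials until
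\begin{equation}\label{flat12}
|\langle f_1-u_{1,I},e(\phi)\rangle_I|\le\sigma,\qquad|\langle f_2-u_{2,I},e(-\phi/2)\rangle_I|\le\sigma
\end{equation}
for all $\phi$ of this form. Call the resulting list $\Omega_I$.

\subsection{Clean intervals}

For intervals of scale $s$ and $\phi(y)=\theta y^2+\xi y$, put
$$
d_J(\theta)=4^s\|Q\theta\|,\qquad d_I(\phi)=4^s\|Q\theta\|+2^s\max_{x\in I}\|Q\phi'(x)\| .
$$
A long interval $J$ is \emph{clean} if $s\ge D^2$, $|\Theta_J|\le\tau^{-3}$, and no difference of two elements of $\Theta_J$ has $d_J\in(Q^{-2},Q^2)$. A short interval $I$ is \emph{clean} if $J(I)$ is clean, $|\Omega_I|\le K$, and no difference of two elements of $\Omega_I$ has $d_I\in(Q^{-2},Q^2)$.

\begin{lm}\label{few}
For $x$ outside a set of probability $O(\tau)$, at most $D^3$ of the intervals $I_s(x)$ are not clean.
\end{lm}

\begin{proof}
The fit of a parent is a competitor on each child, and $\mathcal L_I(v)$ is an average over $I$. Hence the mean of $[u]^2$ does not decrease when we pass to children. It stays below $1$ and grows with each added atom. So the lists at scale $0$ have mean sizes $O(\tau^{-2})$ and $O(\sigma^{-2})$. By Markov's inequality, outside a set of probability $O(\tau)$ the two size conditions hold at every scale.

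For such $x$ there are at most $2K^2$ differences in all. The quantities $d_I$ and $d_J$ drop by a factor of at least $2$ from one scale to the next. Thus each difference spoils $O(\log Q)=O(D\log D)$ scales.
\end{proof}

On clean intervals, the conditions $d_J\le Q^{-2}$ and $d_I\le Q^{-2}$ define equivalence relations on $\Theta_J$ and $\Omega_I$. We call the classes \emph{clusters}. If $I'\subset I$ are both clean, each cluster of $I$ is contained in a cluster of $I'$. The same is true for long intervals. The leading coefficients in a cluster $\al$ of $I$ lie in a single cluster $\bar\al$ of $J(I)$.

A sum $w_1$ or $w_2$ of listed atoms is \emph{admissible} if its coefficients have $\ell^1$ norm $O(K)$. For a sum $w_3$ we require $O(\tau^{-3})$. The fits are admissible by \eqref{fit}. We write $w_{i,\al}$ for the part of $w_i$ in a cluster $\al$, and $\approx$ for equality up to $O(K^{-2})$. Finally, a length $N$ is \emph{admissible} if $\eta^32^s\le N\le2\eta^22^s$.

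We will use two facts about clean intervals $I$ and $J$.

\smallskip
(O) \emph{Atoms from different clusters have inner product $O(K^{-20})$.} For $\Omega_I$ this holds on $I$. Otherwise Weyl's inequality would give $q\le D$ with $4^s\|q\theta\|+2^s\max_I\|q\phi'\|\le D$ for the difference $\phi$. Since $q\mid Q$, this would imply $d_I(\phi)<Q^2$. For $\Theta_J$ it holds on every interval of length at least $\eta^6|J|$, and it remains true if a frequency is shifted by a multiple of $1/Q$. This follows by summing a geometric series.

\smallskip
(P) \emph{Inside a cluster, sums are modulated periodic functions.} If $\phi\in\al$, $\theta$ lies in a cluster $\gamma$ of $J$, and the sums are admissible, then
$$
w_{1,\al}=e(\phi)F_1,\qquad w_{2,\al}=e(-\phi/2)F_2,\qquad w_{3,\gamma}=e_\theta F_3
$$
up to errors $O(K/Q^2)$. This holds within distance $O(|I|)$ of $I$ and $O(|J|)$ of $J$, respectively. Here $F_1,F_2$ have period $2Q$ and $F_3$ has period $Q$. We call the $F_i$ \emph{profiles}. To see this, expand the differences of phases at an endpoint of the interval.

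\smallskip
Thus squared norms add over clusters, up to $\approx$. Moreover, the norm of a sum lying in one cluster is unchanged, up to $O(1/Q)$, on passing to a clean subinterval.

\subsection{The resonant model}

For a clean short interval $I$ define
$$
R_I(w_1,w_2,w_3)=\sum_\al A_{2Q}(w_{1,\al},w_{2,\al},w_{3,\bar\al}),
$$
where $\al$ runs over the clusters of $I$. Put
$$
\mathcal A_I=R_I(u_{1,I},u_{2,I},u_{3,J(I)}).
$$
The first proposition disposes of the uniform parts. The second controls the structured parts.

\begin{prop}\label{pflat}
{\rm(a)} Let $\eta^22^s\le N<2\eta^22^s$. The probability that $I_s(x)$ is clean and $|A_N(x)-\mathcal A_{I_s(x)}(x)|>\eta$ is $O(\eta^2)$.

{\rm(b)} If $I$ is clean at levels $j$ and $j+1$, then $|\mathcal A_I^j-\mathcal A_I^{j+1}|\le\eta_j$ outside a proportion $O(\eta_j^2)$ of $I$.
\end{prop}

\begin{prop}\label{psharp}
The clean short intervals of level $j$ can be partitioned into groups with the following properties.

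{\rm(a)} Among the clean intervals containing $x$, those in any one group are consecutive. The number $n_j(x)$ of groups which occur has mean $O(\ell^2\eta^{-1})$.

{\rm(b)} If $I'\subset I$ are in the same group, then $|\mathcal A_I-\mathcal A_{I'}|\lesssim\eta^{1/12}$ outside a proportion $O(\eta^{5/4})$ of $I'$.
\end{prop}

\begin{proof}[Proof of Theorem~\ref{t4}]
If $I_s(x)$ is clean at level $j$, let $I$ be the largest interval of its group containing $x$, and put $\Phi_s^j(x)=\mathcal A^j_I(x)$.

Sort the intervals which are clean at both levels $j$ and $j+1$ according to their pair of groups. By Proposition~\ref{psharp}(a), the maximal intervals for all pairs have total probability at most $\E(n_j+n_{j+1})\lesssim j^{2C_0}2^j$. Apply Propositions~\ref{pflat}(b) and~\ref{psharp}(b) on each maximal interval. Outside a set of probability $O(j^{2C_0}2^{-j/4})$, we obtain
\begin{equation}\label{chain}
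|\Phi_s^j(x)-\Phi_s^{j+1}(x)|\lesssim2^{-j/12}
\end{equation}
for \emph{every} $s$ such that $I_s(x)$ is clean at both levels.

Choose $j_0$ large in terms of $\ep$. For all $j\ge j_0$, discard these exceptional sets and those of Lemma~\ref{few}. Then choose $M$ large and discard $\{n_{j_0}>M\}$. The total probability discarded is at most $\ep/2$.

For $N$ in the support of $\nu_k$, put
$$
j=\lfloor k^{1/(2C_0)}\rfloor,\qquad s(N)=\lfloor\log_2N\rfloor+2j\le S.
$$
Take $k_0$ so large that $j\ge j_0$. Call $N$ bad for $x$ if $I_{s(N)}(x)$ is clean at level $j$ and $|A_N(x)-\Phi^j_{s(N)}(x)|>C2^{-j/12}$. By Propositions~\ref{pflat}(a) and~\ref{psharp}(b), each $N$ is bad with probability $O(2^{-j})$. So the bad lengths have $\nu_k$-measure at most $2^{-j/2}$, except with probability $O(2^{-j/2})$. For large $k_0$, these exceptions have total probability at most $\ep/2$.

Let $x$ be one of the remaining points. The lengths $N$ for which $I_{s(N)}(x)$ fails to be clean at some level in $[j_0,j]$ have $\nu_k$-measure $O(2^{-k}jD_j^3)=O(2^{-k/2})$. For any other length which is not bad, summing \eqref{chain} gives
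$$
|A_N(x)-\Phi^{j_0}_{s(N)}(x)|\lesssim2^{-j_0/12}.
$$
By the choice of $j_0$, the left side is at most $\ep$. Since $s(N)$ is nondecreasing, $\Phi^{j_0}_{s(N)}(x)$ extends to a sequence with at most $M$ changes. This proves \eqref{fin} with $c=1/(3C_0)$.
\end{proof}

\section{Estimate for the uniform part}\label{s4}

In the first two subsections, $\B$ denotes a quantity $\exp(\log^{O(1)}(2/\de))$ which may grow from line to line. We assume that $N$ exceeds all such quantities that occur. Fix functions $h,f_1$ bounded by $1$, with $h$ supported in $[N^2]$, and define
$$
Ug(y)=\E_{n\in[N]}\,h(y-2n)f_1(y-n)g(y-2n+n^2).
$$
This is a contraction on $\ell^2$, and $Ug$ depends only on the values of $g$ on $[2N^2]$. Moreover
\begin{equation}\label{dual}
\langle Ug,F\rangle=\sum_xh(x)A_N(f_1,\bar F,g)(x).
\end{equation}

\subsection{A large Fourier coefficient}

We use the following results. A nilsequence $F(p(y)\Gamma)$ on $G/\Gamma$ has \emph{size} $\B$ if its degree is $O(1)$, its dimension is at most $\log\B$, and its complexity and Lipschitz norm are at most $\B$. A real polynomial is \emph{major at scale $L$} if each coefficient of degree $d\ge1$ is within $\B L^{-d}$ of a rational with denominator at most $\B$. Horizontal characters are regarded as homomorphisms to $\bbr$.

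\smallskip
(I) Suppose that $|f_2|,|g|\le1$, that $g$ is supported in $[2N^2]$, and that $|\sum_xhA_N(f_1,f_2,g)|\ge\de N^2$. Then $\|g\|_{U^t[2N^2]}\gtrsim\de^{O(1)}$ for an absolute $t$. This is a special case of the main theorem of \cite{KKL}. By \cite[Theorem 1.2]{LSS}, $g$ then has correlation at least $1/\B$ on $[2N^2]$ with a nilsequence of size $\B$.

\smallskip
(II) Let $G$ have step $r$, and let $F$ have a frequency $\xi$ of height at most $\B$ along the last term $G_{(r)}$ of the lower central series. Suppose that $F(p(\mathbf t)\Gamma)$ has size $\B$, and that its mean on $[L]^5$ has modulus at least $1/\B$, where $L$ is large compared with $\B$. Then there are at most $\dim G$ horizontal characters $\psi$ of height at most $\B$ such that each $\psi\circ p$ is major at scale $L$, and $\xi$ vanishes on all $r$-fold commutators of elements of their common kernel. See \cite[Theorem 3]{Len} or \cite[Theorem 5.2]{LSS}.

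\smallskip
(III) Suppose that $\psi\circ p$ is major at scale $L$ for some horizontal characters $\psi$ of height at most $\B$. Then $p=\varepsilon p'\gamma$, where $p'$ takes values in their common kernel, $\varepsilon$ is $(\B,L)$-smooth, and $\gamma$ is $\B$-rational. See \cite{Len} and \cite[Section 5]{LSS}, which refine \cite{GT}.

\begin{lm}\label{large}
If $|F|\le1$ and $\|U^*F\|_2\ge\de N$, then $|\langle U^*F,e_\theta\rangle|\ge N^2/\B$ for some $\theta$.
\end{lm}

\begin{proof}
Put $\Lambda(g)=N^{-2}\langle g,U^*F\rangle$. The function $U^*F$ is bounded by $1$, is supported in $[2N^2]$, and satisfies $\Lambda(U^*F)\ge\de^2$. By \eqref{dual} and (I), there is a nilsequence $\chi$ of size $\B$ with $|\Lambda(\chi)|\ge1/\B$. Let $p$ be its polynomial sequence and $r$ the step of its group $G$. After a Fourier expansion along $G_{(r)}$, we may assume that $\chi$ has a frequency $\xi$ of height at most $\B$.

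Restrict $x$ in \eqref{dual} to a suitable interval of length $N$. In the $(x,n)$ plane, the factors $h$, $f_1$ and $\bar F$ are constant in the directions $(0,1)$, $(-1,1)$ and $(-2,1)$. Three applications of the Cauchy--Schwarz inequality remove them. We find that the sum of
\begin{equation}\label{cube}
\prod_{\om\in\{0,1\}^3}\mathcal C^{|\om|}\chi(Y_\om),\qquad Y_\om=x-\om_2m_2-2\om_3m_3+(n+\om\cdot m)^2,
\end{equation}
over $(x,n,m)$ in a convex subset of $\bbz^5$ of diameter $O(N)$ is at least $N^5/\B$. Here $\mathcal C$ denotes conjugation. Hence \eqref{cube} has mean of modulus at least $1/\B$ on some cube of side $N/\B$. Translate this cube to the origin. Then $Y_\om$ has integer coefficients, with constant term $O(N^2)$, linear coefficients $O(N)$, and quadratic part $L_\om^2$, where $L_\om=n+\om\cdot m$.

We claim the following. If $P_\om$ are real polynomials of bounded degree and $\sum_\om P_\om(Y_\om)$ is major at scale $N$, then there is $\theta$ such that
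\begin{equation}\label{claim}
P_\om(y)-(-1)^{|\om|}\theta y\quad\text{is major at scale $N^2$ for every }\om .
\end{equation}
Let $E\subset\{1,2,3\}$ with $|E|\le 2d$. The coefficient of $n^{2d-|E|}\prod_{i\in E}m_i$ in $\sum c_\om L_\om^{2d}$ is a nonzero multiple of $\sum_{\om\supset E}c_\om$. So the forms $L_\om^{2d}$ are linearly independent for $d\ge2$. For $d=1$, their only relation has coefficients $(-1)^{|\om|}$. If the top degree of the $P_\om$ is $d\ge2$, it follows that each top term $c_\om y^d$ is major at scale $N^2$. Then $c_\om Y_\om^d$ is major at scale $N$, and we subtract it and continue. The case $d=1$ gives \eqref{claim}.

Suppose $r\ge2$. Apply (II) to \eqref{cube} on $G^8$, and write the resulting characters as $\psi=(\psi_\om)$. By \eqref{claim}, each $(\psi_\om-(-1)^{|\om|}\psi_0)\circ p$ is major at scale $N^2$. Let $G'$ be the common kernel of these characters of $G$. For $w\in G'$ and $i=1,2$, let $w^{(i)}\in G^8$ equal $w$ at $\om=0$ and at the $i$th unit vector, and the identity elsewhere. Every $\psi$ vanishes on $w^{(i)}$. The iterated commutator of $w_1^{(1)},w_2^{(2)},\dots,w_r^{(2)}$ is nontrivial only at $\om=0$. Hence $\xi$ vanishes on $G'_{(r)}$.

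Factor $p=\varepsilon p'\gamma$ by (III). Divide $[2N^2]$ into at most $\B$ progressions on which $\varepsilon$ is almost constant and $\gamma\Gamma$ is constant. On each of them, $\chi$ is uniformly close to a nilsequence of size $\B$ on $G'/G'_{(r)}$. The indicator of a progression can be approximated in mean by a trigonometric polynomial whose coefficients have sum of moduli at most $\B$. By pigeonholing, we obtain a nilsequence $\chi'$ of size $\B$ and step at most $r-1$ with $|\Lambda(\chi')|\ge1/\B$.

After $O(1)$ repetitions we reach $r=1$, and we may take $\chi=e(P)$ for a real polynomial $P$. Weyl's inequality applied to \eqref{cube}, together with \eqref{claim}, shows that $P(y)-\theta y$ is major at scale $N^2$ for some $\theta$. One more division into progressions replaces $\chi$ by a linear phase.
\end{proof}

\subsection{The $\ell^2$ estimate}

We record an elementary fact. By Plancherel's theorem, the function $b(x)=\sum_nr_1(x+n)r_2(x+2n)e(tn)$ satisfies
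\begin{equation}\label{bil}
\|\wh b\|_1\le\|r_1\|_2\|r_2\|_2,\qquad\|b\|_2\le\min\big(\|\wh{r_1}\|_\infty\|r_2\|_2,\ \|r_1\|_2\|\wh{r_2}\|_\infty\big).
\end{equation}
To apply this with $n\in[N]$, we change the cutoff $1_{[N]}$ at $O(\ep N)$ points into a trapezoid. The Fourier transform of the trapezoid has $L^1$ norm $O(1/\ep)$.

Let $\mathfrak M_R$ be the set of frequencies within $RN^{-2}$ of a rational with denominator at most $R$. The multilinear Weyl inequality of \cite{KMPWW} (see also \cite{KMT}) gives an absolute $c>0$ such that, for $1\le R\le N^c$,
\begin{equation}\label{weyl}
\|A_N(f,1,g)\|_{\ell^1}\lesssim R^{-c}\|f\|_2\|g\|_2\quad\text{whenever $\wh g=0$ on }\mathfrak M_R .
\end{equation}

\begin{lm}\label{wiener}
For every $\theta$, $0<\ep\le\frac12$ and $N\ge\ep^{-C}$, there is $v$ with $\|\wh v\|_1\le\ep^{-O(1)}$ and $\|U^*Ue_\theta-v\|_2\le\ep N$.
\end{lm}

\begin{proof}
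By \eqref{res}, we may modulate $h$ and $f_1$ and assume $\theta=0$. Let $v$ be the Fourier projection of $U^*U1$ onto $\mathfrak M_R$. Then $\|\wh v\|_1\lesssim R^3$. It remains to bound $\langle Ug,U1\rangle$ when $\wh g=0$ on $\mathfrak M_R$.

Divide $[N^2]$ into intervals $I$ of length $N$. By \eqref{bil}, on $I+[2N]$ the function $\overline{U1}$ is within $O(\ep)$ of a function whose Fourier transform has $L^1$ norm $O(1/\ep)$. Insert this in \eqref{dual}, and use $x+2n=2(x+n)-x$. For suitable frequencies $\xi_I$ we get
$$
|\langle Ug,U1\rangle|\lesssim\ep N\|g\|_2+\ep^{-1}\sum_I\|A_N(f_1e_{2\xi_I},1,g)\|_{\ell^1(I)} .
$$
For alternate intervals $I$, the sets $I+[N]$ are disjoint. So the functions $f_1e_{2\xi_I}$ combine into two functions of $\ell^2$ norm $O(N)$. By \eqref{weyl}, the right side is $O(\ep+\ep^{-1}R^{-c})N\|g\|_2$. Take $R=\ep^{-2/c}$ and adjust $\ep$ by a constant.
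\end{proof}

\begin{proof}[Proof of Theorem~\ref{t3}]
We may assume that $J=[N^2]$, that $\|f_3\|_2=N$, and that the left side exceeds $\de$. Since the left side is at most $1$, it suffices to prove $\|\wh{f_3}\|_\infty\ge N^2/\B$. For a suitable $h$, \eqref{dual} gives $\|Uf_3\|_2\ge\de N/2$. By the spectral theorem, $\|(U^*U)^3f_3\|_2\ge(\de/2)^6N$.

Write $(U^*U)^3f_3=U^*F$ with $F=(UU^*)^2Uf_3$. An integer has $O(N^3)$ representations as a signed sum of five squares of size $O(N^2)$, because $\int_0^1|\sum_{n\le N}e(tn^2)|^5dt\lesssim N^3$; see \cite{B3}. Since $n^2-2n=(n-1)^2-1$, it follows that
$$
|F|\lesssim N^{-2}\|f_3\|_{\ell^1([2N^2])}\lesssim1 .
$$
Lemma~\ref{large} now gives $\theta$ with $|\langle f_3,(U^*U)^3e_\theta\rangle|\ge2\ep N^2$, where $\ep=1/\B$.

Apply Lemma~\ref{wiener} three times, using Fourier inversion and taking a higher power of $\ep$ as the accuracy at each step. We obtain $v$ with $\|\wh v\|_1\le\ep^{-O(1)}$ and $\|(U^*U)^3e_\theta-v\|_2\le\ep N$. Thus $\ep N^2\le|\langle f_3,v\rangle|\le\ep^{-O(1)}\|\wh{f_3}\|_\infty$.
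\end{proof}

\subsection{Periodic functions}

\begin{lm}\label{cyc}
For functions on $\bbz/M\bbz$ and $0<\de\le\frac12$,
$$
\|A_M(F_1,F_2,F_3)\|_1\le\|F_1\|_2\|F_2\|_2\big(\de\|F_3\|_2+\B(\de)\|\wh{F_3}\|_\infty\big),
$$
where $\B(\de)=\exp(\log^C(2/\de))$ does not depend on $M$.
\end{lm}

\begin{proof}
With $\|F_1\|_\infty\|F_2\|_\infty$ on the right, this follows from Theorem~\ref{t3} by taking $f_3=F_31_{[2N^2]}$ and letting $N\to\infty$ through multiples of $M$.

To truncate $F_1$ and $F_2$, we first show that for $P(n)=n^2-n$ or $n^2-2n$, and $t=10/7$,
\begin{equation}\label{hyp}
|\E_{y,n}\,a(y)b(y+P(n))|\lesssim\|a\|_t\|b\|_t .
\end{equation}
The best constant is submultiplicative over the prime powers in $M$, by Minkowski's inequality. So let $M=p^m$, and let $\rho$ be the density of the distribution of $P(n)$. There is $y_0$ such that $\rho(y)\lesssim\gcd(y-y_0,M)^{1/2}$. Hence $\|\rho\|_q\lesssim_q1$ for $q<2$, and Young's inequality gives \eqref{hyp} for every exponent $t>4/3$.

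For odd $p$, the Fourier coefficients of $\rho-1$ are at most $p^{-1/2}$ in modulus. By interpolation, the left side of \eqref{hyp} is at most
$$
|\E a|\,|\E b|+O(p^{-c})\|a-\E a\|_t\|b-\E b\|_t .
$$
We have $|\E a|^2+(t-1)\|a-\E a\|_t^2\le\|a\|_t^2$ by \cite{RX}. So the constant equals $1$ for all large $p$, and \eqref{hyp} follows.

For sets $E_i$ of densities $a_i$, we deduce that
$$
\E A_M(1_{E_1},1_{E_2},1_{E_3})\lesssim\min\big(a_1a_2,\,(a_1a_3)^{0.7},\,(a_2a_3)^{0.7}\big)\le(a_1a_2a_3)^{0.51}.
$$
The last step is a geometric mean with weights $\frac14,\frac38,\frac38$. Normalize $\|F_i\|_2=1$ and decompose each function into dyadic level sets. The parts of $F_1$ and $F_2$ above height $\la$ then contribute $O(\la^{-0.02})$. Take $\la=C\de^{-50}$, and apply the bounded case to the remaining parts with $\de/(2\la^2)$ in place of $\de$.
\end{proof}

\subsection{Passing to the model}

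We return to the setting of Section~\ref{s3}. In the next two lemmas $I$ is clean at level $j$, and $J=J(I)$.

\begin{lm}\label{tame}
Let $w_1,w_2,w_3$ be admissible, with $\|w_1\|_I,\|w_2\|_I\lesssim1$, and let $i\in\{j-1,j\}$. Suppose that each profile of $w_3$ has the form $F'+F''$, where
\begin{equation}\label{prof}
|F'|\le a\le1,\qquad\|F''\|_2\lesssim1,\qquad\|\wh{F''}\|_\infty\lesssim\tau_i .
\end{equation}
Then $|R_I(w_1,w_2,w_3)|\le a\|w_1\|_I\|w_2\|_I+H$ on $I$, where $H\ge0$ has period $2Q$ and mean $O(\eta_i^3)$. The profiles of $u_{3,J}$ satisfy \eqref{prof} with $a=1$ and $i=j$.
\end{lm}

\begin{proof}
By (P) and \eqref{res}, the term of $R_I$ indexed by $\al$ has modulus $|A_{2Q}(F_{1,\al},F_{2,\al},F'+F'')|+O(1/Q)$. The part $F'$ contributes at most $a\|F_{1,\al}\|_2\|F_{2,\al}\|'$ at $x$, where $\|\cdot\|'$ is the $L^2$ norm on the residues with the parity of $x$. In particular it contributes at most $\sqrt2\,a\|F_{1,\al}\|_2\|F_{2,\al}\|_2$. Here and below we absorb this factor $\sqrt2$ into $a$ in the conclusion; we only use that the coefficient is $O(a)$. By Lemma~\ref{cyc}, the part $F''$ contributes a periodic function of mean $O(\eta_i^3)\|F_{1,\al}\|_2\|F_{2,\al}\|_2$. Sum over $\al$, using the Cauchy--Schwarz inequality and (O).

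For $u_{3,J}$ and a cluster containing $\theta$, let $F'(v)$ be the mean of $f_3\overline{e_\theta}$ over $\{y\in J:y\equiv v \bmod Q\}$. By (O) and (P),
$$
\wh{F''}(b/Q)\approx\langle u_{3,J}-f_3,e_{\theta+b/Q}\rangle_J ,
$$
and \eqref{flat3} applies.
\end{proof}

\begin{lm}\label{transfer}
Let $I^\circ$ be $I$ without its last $4\eta^2|I|$ points. For admissible $N$ and $w_3$,
$$
\E_{x\in I^\circ}\big|A_N(f_1,f_2,w_3)-R_I(u_{1,I},u_{2,I},w_3)\big|\lesssim\tau .
$$
\end{lm}

\begin{proof}
For $x\in I^\circ$, only the values of $f_1$ and $f_2$ on $I$ matter. Replace $f_1$ by $u_{1,I}$, and then $f_2$ by $u_{2,I}$. For one atom $e_\theta$ of $w_3$, the identity \eqref{res} turns each error into a bilinear average with linear iterates. By \eqref{flat12}, one of its two functions has Fourier transform bounded by $\sigma|I|$. So \eqref{bil}, with $\ep=\tau^5$ in the trapezoid, bounds the mean error by $O(\tau^5+\tau^{-5}\eta^{-3}\sigma)$. The total over the atoms of $w_3$ is $O(\tau)$.

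Now expand $A_N(u_{1,I},u_{2,I},w_3)$ into triples $e(\phi_1),e(-\phi_2/2),e_{\theta_3}$. Let $\theta_1,\theta_2$ be the leading coefficients of $\phi_1,\phi_2$. The part of the phase which depends on $n$ is
$$
(\theta_1-2\theta_2+\theta_3)n^2+(\phi_1-\phi_2)'(x)\,n .
$$
Suppose that the average in $n$ has mean modulus at least $K^{-20}$ on $I$. By Weyl's inequality and pigeonholing, there is $q\le K^{O(1)}$ with
$$
\|q(\theta_1-2\theta_2+\theta_3)\|\le K^{O(1)}4^{-s},\qquad\|q(\phi_1-\phi_2)'(x)\|\le K^{O(1)}2^{-s},
$$
the latter for a proportion $K^{-O(1)}$ of $x\in I$. The second expression is linear in $x$. After enlarging $q$, Vinogradov's lemma gives $\|q(\theta_1-\theta_2)\|\le K^{O(1)}4^{-s}$, and the second bound then holds on all of $I$. Since $q\mid Q$ and $I$ is clean, $\phi_1$ and $\phi_2$ lie in one cluster $\al$, and $\theta_3\in\bar\al$.

Thus the triples which do not occur in $R_I$ contribute $O(K^{-17})$. For those which do occur, the phase has period $2Q$ in $n$, up to an error $O(Q^{-2})$. So the average over $[N]$ may be replaced by the average over $[2Q]$.
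\end{proof}

\begin{proof}[Proof of Proposition~\ref{pflat}]
(a) Let $J$ be a clean long interval of scale $s$, and put $r=(f_3-u_{3,J})1_J$. Then $\|r\|_2\le\eta^{-2}N$ and $\|\wh r\|_\infty\le\tau\eta^{-4}N^2$. Theorem~\ref{t3} with $\de=\eta^5$ gives $\E_J|A_N(f_1,f_2,r)|\lesssim\eta^3$. We have $x+N^2\in J$ for all but a proportion $O(\eta^4)$ of $x\in J$. Now apply Lemma~\ref{transfer} to $u_{3,J}$ and use Markov's inequality.

(b) Mark the objects of level $j+1$ with a prime. Since $\Theta_J\subset\Theta_J'$, the sum $u_3$ is admissible at both levels, and so is $N=\eta_j^32^s$. By Lemma~\ref{transfer}, both $\mathcal A_I$ and $R_I'(u_1',u_2',u_3)$ are within $O(\tau_j)$ of $A_N(f_1,f_2,u_3)$ in mean on $I^\circ$. By \eqref{flat3}, $u_3'-u_3$ has correlation at most $2\tau_j$ on $J$ with every $e_\theta$. So its profiles satisfy \eqref{prof} with $a=0$ and with $\tau_j$ on the right. Lemma~\ref{tame} at level $j+1$ gives $\E_I|R'_I(u_1',u_2',u_3'-u_3)|\lesssim\eta_j^3$. Markov's inequality finishes the proof.
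\end{proof}

\section{Estimate for the structured part}\label{s5}

\subsection{A local improving estimate}

The next lemma is the source of the exponent $5/4$. We need it on every clean short interval, and not merely on average over a long one.

\begin{lm}\label{improve}
Let $I$ be clean, and let $w$ be an admissible sum of atoms $e_\theta$ with $\|w\|_{J(I)}^2\lesssim\eta$. Then $|R_I(u_{1,I},u_{2,I},w)|\lesssim\eta^{1/12}$ outside a proportion $O(\eta^{5/4})$ of $I$.
\end{lm}

\begin{proof}
Let $N=\eta^22^s$ and $Pv(x)=\E_{N<n\le2N}\,v(x+n^2)$. Apply Lemma~\ref{transfer} to $2A_{2N}-A_N$. It then suffices to prove the same bound for $P|w|$.

Put $\ep=\eta^{1/12}$. A Bernstein polynomial in $|w|^2$ gives a trigonometric polynomial $v$ with $|v-(|w|-\ep)_+|\le\eta$, whose coefficients have $\ell^1$ norm at most $\exp(K^{O(1)})$. This is smaller than any fixed power of $N$, because $s\ge D^2$ and $C_1$ is large. Fix $x_0\in I$ and let $J_0=x_0+[4N^2]$. By (O) and (P) we have $\|w\|_{J_0}^2\lesssim\eta$, and hence
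$$
\E_{J_0}|v|\lesssim\eta/\ep,\qquad\|v\|_{J_0}^2\lesssim\eta .
$$

Let $k(y)=(2N\sqrt y)^{-1}1_{(N^2,4N^2]}(y)$, and let $G(a/q)=O(q^{-1/2})$ be the normalized quadratic Gauss sum. The circle method gives, uniformly in $\theta$,
$$
\E_{N<n\le2N}\,e(\theta n^2)=\sum_{q\le N^{1/20}}\ \sum_{(a,q)=1}G(a/q)\,\wh k(a/q-\theta)+O(N^{-c}).
$$
Apply this to each frequency of $v$. For $x\in I$, the translates of $k$ by $x$ and by $x_0$ differ by $O(|I|N^{-2})$ in $\ell^1$. Therefore, on $I$,
$$
Pv(x)=\sum_{a/q}G(a/q)V(a/q)e(ax/q)+O(\eta),
$$
where $V(a/q)=\sum_yk(y-x_0)v(y)e(-ay/q)$.

We have $|V|\lesssim\eta/\ep$, so the terms with $q\le\eta^{-5/12}$ have sum $O(\ep)$. The large sieve gives $\sum|V|^2\lesssim\eta$. It also shows that the remaining terms have mean square $O(\eta^{17/12})$ on $I$. They exceed $\ep$ on a proportion $O(\eta^{5/4})$ of $I$. Since $P|w|\le|Pv|+2\ep$, the lemma follows.
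\end{proof}

\subsection{Following the clusters}

Define the \emph{weight} of a cluster $\gamma$ of a clean long interval by
$$
\mathrm{wt}(\gamma)=2-\ell^{-1}\lfloor\log_2|\gamma|\rfloor .
$$
For a cluster $\al$ of a clean short interval, put $\mathrm{wt}(\al)=\mathrm{wt}(\bar\al)$. Weights lie in $[1,2]$, are multiples of $1/\ell$, and do not increase as we descend.

The next lemma applies in two settings. In the first, the intervals are long, $F=f_3$ and $u_I=u_{3,I}$. In the second, they are short, $F=(f_1,f_2)$ and $u_I=(u_{1,I},u_{2,I})$. In that case squared norms and $\mathcal L_I$ are summed over the two components.

\begin{lm}\label{track}
The clean intervals can be partitioned into stopping time trees whose tops have total length $O(\ell^2\eta^{-1}|I^*|)$, with the following property. Let $I'\subset I$ be in the same tree. Then there is a set $\mathcal G$ of clusters of $I$ which lie in distinct clusters of $I'$, with unchanged weights, such that $v=\sum_{\al\in\mathcal G}u_{I,\al}$ satisfies
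$$
\|u_I-v\|_I^2+\|u_{I'}-v\|_{I'}^2\lesssim\eta .
$$
\end{lm}

\begin{proof}
The \emph{mass} of a cluster $\al$ of $I$ is $m(\al)=[u_{I,\al}]_I^2$. The masses have sum at most $3$. Let $\la$ range over the $O(\ell)$ powers of $2$ in $[K^{-3},4]$, and put
$$
\mathcal E(I)=\sum_\la\sum_\al\big(m(\al)-\la\,\mathrm{wt}(\al)\big)_+ .
$$

\emph{Step 1: the stopping rule.} Let $I_0$ be a top. Let $\mathcal S_\la$ be the set of its clusters with $m(\al)>\la\,\mathrm{wt}(\al)$, and let $v_\la=\sum_{\al\in\mathcal S_\la}u_{I_0,\al}$. For $I\subset I_0$ put
$$
\mathcal M(I)=\sum_\la\Big(\mathcal L_I(v_\la)-\la\sum_{\al\in\mathcal S_\la}\mathrm{wt}(\al)\Big).
$$
This is the mean over $I$ of a fixed function which is bounded above by $O(\ell)$. By \eqref{fit} and (O), $\mathcal M(I_0)\approx\mathcal E(I_0)$.

Let $I\subset I_0$ be clean, and let $\beta$ be a cluster of $I$. If $\beta$ contains no member of $\mathcal S_\la$, put $\Delta_{\la,\beta}=(m(\beta)-\la\,\mathrm{wt}(\beta))_+$. Otherwise put
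$$
\Delta_{\la,\beta}=[u_{I,\beta}-v_{\la,\beta}]_I^2+\la\Big(\sum_{\al\in\mathcal S_\la,\ \al\subset\beta}\mathrm{wt}(\al)-\mathrm{wt}(\beta)\Big).
$$
These numbers are nonnegative. Let $\Delta(I)$ be their sum. By \eqref{fit} and (O),
\begin{equation}\label{defect}
\mathcal E(I)-\mathcal M(I)\ge\Delta(I)-O(K^{-2}).
\end{equation}
The first tops are the maximal clean intervals. The successors of a top $I_0$ are the maximal clean intervals $I\subsetneq I_0$ with $\Delta(I)>\eta/\ell$, and they become new tops. The tree of $I_0$ consists of its clean subintervals which lie in no successor.

\emph{Step 2: counting the tops.} Let $Z(I_0)$ be the part of $I_0$ not covered by successors. These sets are disjoint for different tops. By \eqref{defect}, with sums over the successors of $I_0$,
$$
|I_0|\mathcal E(I_0)+\frac\eta\ell\sum|I|\le\sum|I|\mathcal E(I)+O(\ell)|Z(I_0)|+O(K^{-2})|I_0| .
$$
Sum over all tops. Every term $|I|\mathcal E(I)$ on the right also occurs on the left. Since $K^{-2}$ is much smaller than $\eta/\ell$, we obtain the stated bound on the total length.

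\emph{Step 3: comparison with the top.} Let $I$ be in the tree of $I_0$, so that $\Delta(I)\le\eta/\ell$. The \emph{height} of a cluster $\al$ of $I_0$ is the largest $\la$ with $\al\in\mathcal S_\la$. It satisfies $\la\le2$ and $m(\al)\le4\la$. Clusters without a height have total mass $O(K^{-2})$.

Call a cluster $\al$ of height $\la$ \emph{good for $I$} if it is the only member of $\mathcal S_\la$ in the cluster $\beta\supset\al$ of $I$, and $\mathrm{wt}(\beta)=\mathrm{wt}(\al)$. Good clusters lie in distinct clusters of $I$.

Suppose that $\beta$ contains $n$ members of $\mathcal S_\la$, including one of height $\la$ which is not good. Then either $n\ge2$ or the weight has dropped. In both cases
\begin{equation}\label{cost}
\Delta_{\la,\beta}\ge\la n/(2\ell).
\end{equation}
Hence the clusters which are not good have total mass $O(\eta)$.

Next we examine a cluster $\beta$ of $I$. There are three cases.
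\begin{itemize}
\item If $\beta$ contains a good cluster $\al$, of height $\la$, then $[u_{I,\beta}-u_{I_0,\al}]_I^2\le\Delta_{\la,\beta}$.
\item If $\beta$ contains no good cluster, and $\la$ is the largest height occurring in it, then \eqref{cost} gives
$$m(\beta)\le\Delta_{2\la,\beta}+4\la\le\Delta_{2\la,\beta}+8\ell\Delta_{\la,\beta}.$$
\item If no height occurs in $\beta$, then $m(\beta)\le\Delta_{\la,\beta}+O(K^{-3})$ for the smallest $\la$.
\end{itemize}
Summing over $\beta$, we see that the sum of $u_{I_0,\al}$ over the good clusters is within $O(\eta^{1/2})$ of $u_I$ in $L^2(I)$.

\emph{Step 4: two intervals of a tree.} Let $v_0$ be the sum of $u_{I_0,\al}$ over the clusters which are good for both $I$ and $I'$. By Step 3, (O) and (P),
$$
\|u_I-v_0\|_I^2+\|u_{I'}-v_0\|_{I'}^2\lesssim\eta .
$$
Let $\mathcal G$ consist of the clusters of $I$ which contain these $\al$. They lie in distinct clusters of $I'$ and keep their weights. By (O), $\|u_I-v\|_I^2+\|v-v_0\|_I^2\lesssim\eta$. By (O) and (P), $\|v-v_0\|_{I'}^2\approx\|v-v_0\|_I^2$. This proves the lemma.
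\end{proof}

\subsection{Stability of the model}

\begin{proof}[Proof of Proposition~\ref{psharp}]
Put two clean short intervals in the same group if they lie in the same tree of short intervals, and their long intervals lie in the same tree of long intervals. Along the chain of clean intervals containing $x$, each tree forms a consecutive run. So (a) follows from Lemma~\ref{track}.

Let $I'\subset I$ be in one group, and put $J=J(I)$ and $J'=J(I')$. Write $u_i$ for the fits on $I,J$ and $u_i'$ for the fits on $I',J'$. Let $\mathcal G$ and $(v_1,v_2)$ be given by Lemma~\ref{track} for the short intervals.

Call a cluster of $J$ \emph{stable} if the cluster of $J'$ containing it has the same weight. Distinct stable clusters lie in distinct clusters of $J'$. Indeed, if two disjoint sets have the same value of $\lfloor\log_2|\gamma|\rfloor$, then their union has a larger value. Let $v_3$ be the part of $u_3$ in the stable clusters. These include the clusters supplied by Lemma~\ref{track} for $J'\subset J$. That lemma, with (O) and (P), therefore gives
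\begin{equation}\label{third}
\|v_3-u_3'\|_{J'}^2\lesssim\eta .
\end{equation}

For $\al\in\mathcal G$, the cluster $\bar\al$ is stable. Hence $R_I(v_1,v_2,u_3)$ and $R_{I'}(v_1,v_2,v_3)$ consist of exactly the same triples of atoms, and they are equal. It follows that
\begin{align*}
\mathcal A_I-\mathcal A_{I'}={}&\big(R_I(u_1,u_2,u_3)-R_I(v_1,v_2,u_3)\big)\\
&+\big(R_{I'}(v_1,v_2,v_3)-R_{I'}(u_1',u_2',v_3)\big)+R_{I'}(u_1',u_2',v_3-u_3').
\end{align*}

The nonzero profiles of $v_3$ on $J'$ are modulations of profiles of $u_3$ on $J$, so they satisfy \eqref{prof}. By Lemma~\ref{tame}, the first two differences are bounded by $O(\eta^{1/2})+H$, where $H$ has period $2Q$ and mean $O(\eta^3)$. Since $|I'|\ge2Q$, we have $H\le\eta$ outside a proportion $O(\eta^2)$ of $I'$. The last term is controlled by \eqref{third} and Lemma~\ref{improve}. This proves (b).
\end{proof}

\begin{rmk}\label{last}
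The exceptional lengths in Theorem~\ref{t1} have two sources. First, we discard the scales which are not clean. Second, the model needs $N>Q=D!$, so at length $N$ we can only reach the level $j\approx(\log\log N)^c$. The failure probability $2^{-j}$ is then not summable over dyadic $N$. To prove Conjecture~\ref{conj} for this pattern along these lines, one would have to work without a common period, as the Ionescu--Wainger theory does in \cite{KMT,KMPWW}. We have not been able to do this in the presence of the symmetry \eqref{res}.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{AM} I. Assani and R. Moore, \emph{Extension of Wiener--Wintner double recurrence theorem to polynomials}, J. Anal. Math. 134 (2018).

\bibitem{BL1} V. Bergelson and A. Leibman, \emph{Polynomial extensions of van der Waerden's and Szemer\'edi's theorems}, J. Amer. Math. Soc. 9 (1996).

\bibitem{BL2} V. Bergelson and A. Leibman, \emph{A nilpotent Roth theorem}, Invent. Math. 147 (2002).

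\bibitem{B3} J. Bourgain, \emph{On $\Lambda(p)$-subsets of squares}, Israel J. Math. 67 (1989).

\bibitem{B1} J. Bourgain, \emph{Pointwise ergodic theorems for arithmetic sets}, Publ. Math. IH\'ES 69 (1989).

\bibitem{B2} J. Bourgain, \emph{Double recurrence and almost sure convergence}, J. Reine Angew. Math. 404 (1990).

\bibitem{CDKR} M. Christ, P. Durcik, V. Kova\v c and J. Roos, \emph{Pointwise convergence of certain continuous-time double ergodic averages}, Ergodic Theory Dynam. Systems 42 (2022).

\bibitem{CDR} M. Christ, P. Durcik and J. Roos, \emph{Trilinear smoothing inequalities and a variant of the triangular Hilbert transform}, Adv. Math. 390 (2021).

\bibitem{Fr} N. Frantzikinakis, \emph{Multiple ergodic averages for three polynomials and applications}, Trans. Amer. Math. Soc. 360 (2008).

\bibitem{Fu} H. Furstenberg, \emph{Ergodic behavior of diagonal measures and a theorem of Szemer\'edi on arithmetic progressions}, J. Anal. Math. 31 (1977).

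\bibitem{GT} B. Green and T. Tao, \emph{The quantitative behaviour of polynomial orbits on nilmanifolds}, Ann. of Math. 175 (2012).

\bibitem{HZ} D. He and X. Zhu, \emph{A Roth theorem in $\bbr^2$ and a related ergodic theorem}, arXiv preprint, July 2026.

\bibitem{HK} B. Host and B. Kra, \emph{Convergence of polynomial ergodic averages}, Israel J. Math. 149 (2005).

\bibitem{KMPWW} D. Kosz, M. Mirek, S. Peluse, R. Wan and J. Wright, \emph{The multilinear circle method and a question of Bergelson}, arXiv:2411.09478.

\bibitem{KMT} B. Krause, M. Mirek and T. Tao, \emph{Pointwise ergodic theorems for non-conventional bilinear polynomial averages}, Ann. of Math. 195 (2022).

\bibitem{KKL} N. Kravitz, B. Kuca and J. Leng, \emph{Quantitative concatenation for polynomial box norms}, arXiv:2407.08636.

\bibitem{LT} M. Lacey and C. Thiele, \emph{$L^p$ estimates on the bilinear Hilbert transform for $2<p<\infty$}, Ann. of Math. 146 (1997).

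\bibitem{Lei} A. Leibman, \emph{Convergence of multiple ergodic averages along polynomials of several variables}, Israel J. Math. 146 (2005).

\bibitem{Len} J. Leng, \emph{Efficient equidistribution of nilsequences}, arXiv:2312.10772.

\bibitem{Len2} J. Leng, \emph{Efficient equidistribution of periodic nilsequences and applications}, arXiv:2306.13820.

\bibitem{LSS} J. Leng, A. Sah and M. Sawhney, \emph{Quasipolynomial bounds on the inverse theorem for the Gowers $U^{s+1}[N]$-norm}, arXiv:2402.17994.

\bibitem{OA} OpenAI, \emph{Pointwise multiple ergodic averages for mixing transformations}, preprint, October 2026, github.com/openai/math.

\bibitem{PP} S. Peluse and S. Prendiville, \emph{Quantitative bounds in the nonlinear Roth theorem}, Invent. Math. 238 (2024).

\bibitem{RX} \'E. Ricard and Q. Xu, \emph{A noncommutative martingale convexity inequality}, Ann. Probab. 44 (2016).

\bibitem{Song} H. Song, \emph{Pointwise ergodic theorems on nilpotent groups of arbitrary step}, arXiv:2612.34171.

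\bibitem{W} M. Walsh, \emph{Norm convergence of nilpotent ergodic averages}, Ann. of Math. 175 (2012).

\end{thebibliography}

\end{document}
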